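# Banach's isometric problem: continuous functions and quantitative stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real, complex or quaternionic vector space and let $2\le n<\dim X$. We prove that a continuous function on $X\setminus\{0\}$ whose restrictions to the $n$-dimensional subspaces are linearly equivalent is a function of a Euclidean norm. This removes the Lipschitz, homogeneity and definiteness hypotheses from the theorem of Acuaviva and Kania. We also prove a power-type stability estimate in Banach's isometric problem, for every $n$ and all three fields. For real norms and $n=2$ we obtain the optimal, linear, estimate.

## 1. Introduction

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, $\delta=\dim_{\mathbb R}\mathbb F$ and $n\ge2$. Put
$$N=\delta(n+1),\qquad d=\delta n,\qquad q=\delta(n-1).$$
Vector spaces are right $\mathbb F$-spaces. Unless stated otherwise, subspaces and dimensions are taken over $\mathbb F$, while *linear* means real-linear.

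A function is *circled* if $f(xa)=f(x)$ whenever $|a|=1$. A *Euclidean norm* is one induced by a real inner product. It is *Hermitian* if it is also circled. It then comes from an $\mathbb F$-Hermitian form by polarisation [AK, Lemma 5.1].

### Previous results

Banach asked in 1932 whether a normed space whose $n$-dimensional subspaces are all isometric must be an inner product space. Partial answers were given in [AMU, Gr, BHJM, BM, IMN]; in particular, Gromov [Gr] settled all even $n$. Lu and Yang [LY] completed the real case. The complex case was proved by Acuaviva and Kania [AK] and by Dai, Deng, Shi, Wu and Yang [DDSWY].

The most general result known to me is the main theorem of [AK]. It concerns $\mathbb F\in\{\mathbb C,\mathbb H\}$ and a function $p\ge0$ that is definite, absolutely homogeneous, and Lipschitz on the spheres of $(n+1)$-dimensional subspaces. If the restrictions of $p$ to the $n$-dimensional subspaces are linearly equivalent, then $p$ is a Hermitian norm. That paper also treats real Lipschitz star bodies for odd $n$.

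The only quantitative results known to me concern $\mathbb F=\mathbb R$ and $n=2$. Aishwarya and Faifman [AF] proved that if the planes of a real normed space of dimension at least three are pairwise $(1+\varepsilon)$-isomorphic, then they are $(1+C\varepsilon^{1/3})$-Euclidean.

### New results

Let $Y$ be a topological space whose points are separated by continuous real functions, for example a metric space.

**Theorem A.** *Let $2\le n<\dim X$, and let $f:X\setminus\{0\}\to Y$ be continuous on $V\setminus\{0\}$ for every $(n+1)$-dimensional subspace $V$. Suppose that for any two $n$-dimensional subspaces $H,H'$ there is a linear bijection $T:H\to H'$ with $f(Tx)=f(x)$ for $x\in H\setminus\{0\}$. Then*
$$f(x)=\gamma(\|x\|)$$
*for a Euclidean norm on $X$ and a continuous $\gamma:(0,\infty)\to Y$. The norm can be taken Hermitian if $f$ is circled, or if the maps $T$ can be chosen $\mathbb F$-linear.*

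Conversely, every function $\gamma(\|x\|)$ satisfies the hypothesis.

**Corollary.** *Let $2\le n<\dim X$.*

1. *Let $p:X\to[0,\infty)$ be positively homogeneous, not identically zero, and continuous on finite-dimensional subspaces. If its restrictions to the $n$-dimensional subspaces are linearly equivalent, then $p$ is a Euclidean norm. In particular, a star body with positive continuous radial function and linearly equivalent central $n$-sections is an ellipsoid.*
2. *Let $X$ be a topological vector space whose topology is given by a translation-invariant metric $\rho$. If its $n$-dimensional subspaces are isometric as metric spaces, then $\rho(x,y)=\gamma(\|x-y\|)$ for a Euclidean norm that induces the topology.*

Part 1 is immediate and contains the main theorem of [AK].

For part 2, recall Charzyński's theorem [Ch]: a surjective isometry fixing $0$ between finite-dimensional real metric linear spaces with invariant metrics is linear. So Theorem A applies to $f=\rho(\cdot,0)$. Restricting to a line shows that $\gamma(t_j)\to0$ if and only if $t_j\to0$, so the topologies agree. The corresponding theorem of [AK] requires convex or Lipschitz star-shaped balls; here nothing is assumed about the balls.

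Continuity in Theorem A cannot be replaced by Borel measurability. Put $p(x)=|x|$ if the first nonzero real coordinate of $x$ is positive, and $p(x)=2|x|$ otherwise. Apply Gram–Schmidt to the coordinate functionals restricted to any subspace. This gives orthonormal coordinates on that subspace in which $p$ has the same description.

For stability we use the following condition, with $\varepsilon>0$.

> $(*_\varepsilon)$ For any two $n$-dimensional subspaces $H,H'$ there is a linear bijection $T:H\to H'$ with $p(x)\le p(Tx)\le(1+\varepsilon)p(x)$ on $H$.

**Theorem B.** *Let $2\le n<\ell<\infty$. Let $p$ be a positively homogeneous, $L$-Lipschitz function on $\mathbb F^\ell$ with $p(x)\ge|x|$, and assume $(*_\varepsilon)$. Then there is a Euclidean norm, Hermitian if $p$ is circled, such that*
$$\|x\|\le p(x)\le(1+C\varepsilon^{\alpha})\|x\|,\qquad \alpha=N^{-3N^2},\quad C=C(\ell,L).$$
*For an arbitrary $\mathbb F$-norm satisfying $(*_\varepsilon)$, the same conclusion holds with $C=C(\ell)$.*

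**Theorem C.** *For real norms and $n=2$, Theorem B holds with $\alpha=1$.*

The exponent $1$ is optimal, since a norm at Banach–Mazur distance $1+\Delta$ from Euclidean space satisfies $(*_\varepsilon)$ with $1+\varepsilon=(1+\Delta)^2$. I do not know whether $\alpha=1$ is possible in general. The constants $C$ involve compactness arguments and are not explicit.

### Method

The central idea, that a degree integral makes powers of the model norm polynomial, is due to Lu and Yang. Covariance normalisation, equivariant retraction and the use of unique factorisation also come from [LY]. The bundle of equivalences goes back to Gromov. We add three ingredients.

* We integrate over a disc whose boundary corresponds to a single hyperplane. This avoids homotopy groups of Lie groups and works in both parities.
* For continuous $f$, Radon transform smoothing gives frames of Sobolev class $W^{1,q}$. A cancellation shows that the relevant Jacobian, which has $N-1$ derivative columns, contains at most $q$ uncontrolled factors.
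* A quantitative lifting theorem handles approximate symmetries, which need not form a group.

## 2. A degree formula on a disc

Let $V=\mathbb F^{n+1}$, with its standard Hermitian product $\langle\cdot,\cdot\rangle$, and write $x\cdot y=\operatorname{Re}\langle x,y\rangle$. Regard $E=\mathbb F^n$ as a real Euclidean space. The unit spheres are $S_V$ and $S_E$. Let $\mathrm{Pol}_m\subset C(S_E)$ be the space of real homogeneous polynomials of degree $m$. Distances in $C(S_E)$ are uniform.

For a *pole* $e\in S_V$, define
$$D=\{z\in V:z\cdot e=0,\ |z|\le\pi\},\qquad u(z)=e\cos|z|+z\frac{\sin|z|}{|z|},$$
$$H(z)=\{x\in V:\langle u(z),x\rangle=0\}.$$
The smooth map $u$ sends $\partial D$ to $-e$, and the interior of $D$ diffeomorphically onto $S_V\setminus\{-e\}$. Every hyperplane is some $H(z)$. Choose orthonormal coordinates on $D$ for which $u$ preserves orientation.

A *frame* is a continuous map $A:D\to\operatorname{Hom}_{\mathbb R}(E,V)$ such that each $A_z$ is an isomorphism onto $H(z)$. For a smooth frame put
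$$J_A(z,y)=\det(A_zy,\partial_1A_zy,\dots,\partial_{N-1}A_zy),\qquad M(A)=\sup_{y\in S_E}\int_D|J_A(z,y)|\,dz.$$
For fixed $z$, $J_A(z,y)$ is a homogeneous polynomial of degree $N$ in $y$.

**Lemma 2.1.** *Let $A$ be a frame, let $y\neq0$, and put $w(z)=A_zy/|A_zy|$. Then*
$$\deg(w,D,\theta)=\begin{cases}1,&\theta\cdot e>0,\\(-1)^N,&\theta\cdot e<0.\end{cases}$$
*In particular $w(D)=S_V$. If $N$ is odd, then $w(\partial D)$ is the whole equator $\{\theta\cdot e=0\}$.*

*Proof.* Since $w\cdot u=0$, the maps $w_t^\pm=w\cos t\pm u\sin t$, $0\le t\le\pi/2$, are homotopies in $S_V$ from $w$ to $\pm u$. On $\partial D$ we have $w_t^\pm\cdot e=\mp\sin t$. Hence $w$ has the degree of $u$ over the open upper hemisphere, and the degree of $-u$ over the open lower hemisphere. These degrees are $1$ and $(-1)^N$.

The compact set $w(D)$ therefore contains both open hemispheres. If $N$ is odd, the degree jumps at every point of the equator, so every such point lies in $w(\partial D)$. ∎

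**Proposition 2.2.** *Let $p$ on $V$ and $h$ on $E$ be continuous and positively homogeneous, with values in $[1/L,L]$ on the unit spheres. Let $A$ be a smooth frame with*
$$|p(A_zy)-h(y)|\le\eta\le\frac1{2L}\qquad(z\in D,\ y\in S_E).$$
*Then*
$$\operatorname{dist}(h^2,\mathrm{Pol}_2)\le C(N,L)\,\bigl(\eta M(A)\bigr)^{1/(N+2)}.$$

*Proof.* Let $m\ge N$ be even. The function $(x\cdot e)^{m-N}p(x)^{-m}$ is positively homogeneous of degree $-N$, and the Jacobian of $w$ is $J_A/|A_zy|^N$. Change of variables with degree, together with Lemma 2.1, gives
$$\int_D\frac{(A_zy\cdot e)^{m-N}}{p(A_zy)^m}J_A(z,y)\,dz=\int_{S_V}\frac{|\theta\cdot e|^{m-N}}{p(\theta)^m}\,d\theta=:c_m.$$
Here we used $m-N\equiv N\pmod 2$. The constant $c_m$ has a positive lower bound depending only on $m,N,L$.

Multiply by $h(y)^m$. For $y\in S_E$ we have $|A_zy|\le C$ and $h(y)^m/p(A_zy)^m=1+O(\eta)$. Hence
$$c_mh(y)^m=\int_D(A_zy\cdot e)^{m-N}J_A(z,y)\,dz+O(\eta M(A)).$$
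The integral belongs to $\mathrm{Pol}_m$. Thus
$$\operatorname{dist}(h^m,\mathrm{Pol}_m)\le C(m,N,L)\,\eta M(A)\qquad(m\ge N\text{ even}).\tag{1}$$

Put $b=\lceil N/2\rceil$ and $k=2b+1\le N+2$. Since $\operatorname{dist}(h^2,\mathrm{Pol}_2)\le L^2$, it is now enough to prove the following, for all continuous $G:S_E\to[L^{-2},L^2]$:
$$\operatorname{dist}(G,\mathrm{Pol}_2)^k\le C\max_{b\le j\le b+k}\operatorname{dist}(G^j,\mathrm{Pol}_{2j}).\tag{2}$$

Suppose (2) fails. Then along some sequence of functions $G$, the numbers $\Delta=\operatorname{dist}(G,\mathrm{Pol}_2)$ are positive and the maximum in (2) is $o(\Delta^k)$. Let $Q\in\mathrm{Pol}_2$ be a best approximation to $G$, and put $\phi=(G-Q)/\Delta$. Both $\Delta$ and $Q$ stay bounded, and
$$\|\phi\|_\infty=\operatorname{dist}(\phi,\mathrm{Pol}_2)=1.$$
Expanding $(G-Q)^i$ shows that $\operatorname{dist}(G^b\phi^i,\mathrm{Pol}_{2b+2i})\to0$ for $0\le i\le k$. So along a subsequence we have uniform limits
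$$G^b\to P\in\mathrm{Pol}_{2b},\qquad G^b\phi\to R\in\mathrm{Pol}_{2b+2},\qquad G^b\phi^k\to W\in\mathrm{Pol}_{2b+2k}.$$
Here $P>0$ on $S_E$, $\phi\to R/P$ uniformly, and $R\ne0$.

The identity $R^k=WP^{k-1}$ holds on the sphere, and hence as an identity of homogeneous polynomials. Suppose an irreducible polynomial has multiplicity $\mu$ in $P$ and $\mu'$ in $R$. Then $\mu'\ge\mu-\mu/k>\mu-1$, because $\mu\le2b<k$. So $P$ divides $R$, and $R/P\in\mathrm{Pol}_2$. This contradicts $\operatorname{dist}(\phi,\mathrm{Pol}_2)=1$. ∎

**Lemma 2.3.** *Let $\phi:\mathbb R^m\to\mathbb R$ be continuous and positively homogeneous of degree two, where $m\ge2$, and let $\theta\ge0$. Suppose that on every real two-dimensional subspace, $\phi$ is within $\theta|x|^2$ of a quadratic form. Then $\phi$ is within $C(m)\theta|x|^2$ of a quadratic form on $\mathbb R^m$.*

*Proof.* Let $I_i$ be quadratic Lagrange interpolation at $-1,0,1$ in the $i$th variable. It is a bounded operator on $C([-1,1]^m)$. Every affine line lies in a two-dimensional subspace, so $\|\phi-I_i\phi\|_\infty\le C\theta$. By telescoping, the polynomial $P=I_1\cdots I_m\phi$ satisfies $\|\phi-P\|_\infty\le C\theta$ on the cube.

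For $|x|=1$, the polynomial $t\mapsto P(tx)-t^2\phi(x)$ has degree at most $2m$ and is $O(\theta)$ on $[0,1]$. Its $t^2$ coefficient is therefore $O(\theta)$. The quadratic part of $P$ is the required form. ∎

## 3. Proof of Theorem A

Until §3.3 we assume $X=V$. Let $\mathbf P$ be the compact manifold of hyperplanes of $V$, with a unitarily invariant metric and probability measure.

Identify one hyperplane with $E$, and let $g:E\setminus\{0\}\to Y$ be the corresponding restriction of $f$. Put
$$G=\{T\in GL_{\mathbb R}(E):g\circ T=g\},$$
$$\mathrm{Iso}(H)=\{A:E\to H\text{ a linear bijection}:f\circ A=g\}.$$
The group $G$ is closed, but is not yet known to be compact. It acts freely and transitively on the right on each $\mathrm{Iso}(H)$.

### 3.1. Local equivalences

The first lemma is a form of the classical $L^2$ smoothing property of Radon transforms; compare [St]. For $\lambda,y\in\mathbb F^n$, write $\lambda y=\sum\lambda_iy_i$.

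**Lemma 3.1.** *Suppose $q$ is even. Let $k$ be a continuous real function with compact support in $(E\setminus\{0\})\times\mathbb F$. Then*
$$I_k(\lambda)=\int_Ek(y,\lambda y)\,dy$$
*is a uniform limit of smooth functions whose gradients are bounded in $L^q(\{|\lambda|<1\})$.*

*Proof.* First let $k$ be smooth, with compact support in $\{c_1\le|y|\le c_2\}\times\mathbb F$, where $c_1>0$. Let $\hat k(y,\tau)$ be its Fourier transform in the second variable, for the pairing $\operatorname{Re}(\tau t)$.

Use Fourier inversion, the identity $\operatorname{Re}(\tau\lambda y)=\operatorname{Re}(\lambda y\tau)$, and the substitution $\xi=y\tau$. This gives
$$I_k(\lambda)=c\int_E e^{\sqrt{-1}\operatorname{Re}(\lambda\xi)}\mu(\xi)\,d\xi,\qquad \mu(\xi)=\int_{\mathbb F}\hat k(\xi\tau^{-1},\tau)|\tau|^{-d}\,d\tau.$$
The last integrand is supported where $|\xi|/c_2\le|\tau|\le|\xi|/c_1$. The integral of $|\tau|^{-d}$ over that region is $C|\xi|^{\delta-d}=C|\xi|^{-q}$. By Cauchy–Schwarz and Plancherel,
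$$\int|\xi|^q|\mu(\xi)|^2d\xi\le C\iint|\hat k(\xi\tau^{-1},\tau)|^2|\tau|^{-d}\,d\tau\,d\xi=C'\|k\|_2^2.$$
With $r=q/2$, this says $\|\nabla^rI_k\|_2\le C\|k\|_2$. Also $\|I_k\|_\infty\le C\|k\|_\infty$.

The Gagliardo–Nirenberg inequality on a ball [Ni] states that, for integers $r\ge1$,
$$\|\nabla I\|_{2r}\le C\bigl(\|\nabla^rI\|_2^{1/r}\|I\|_\infty^{1-1/r}+\|I\|_\infty\bigr).$$
Hence $\|\nabla I_k\|_q\le C(\|k\|_2+\|k\|_\infty)$ on the unit ball. For continuous $k$, apply these estimates to its mollifications. ∎

**Lemma 3.2.** *Every $H_0\in\mathbf P$ has a neighbourhood $U$ with a continuous map $s:U\to\operatorname{Hom}_{\mathbb R}(E,V)$ such that $s(H)\in\mathrm{Iso}(H)$. If $q$ is even, $s$ can be chosen to be a uniform limit of smooth maps $s_j$, with each $s_j(H)$ an isomorphism onto $H$ and $\sup_j\int_U|ds_j|^q<\infty$.*

*Proof.* Choose unitary coordinates with $H_0=E\times\{0\}$. The nearby hyperplanes are the images of $\iota_\lambda(y)=(y,\lambda y)$. Put $f_\lambda=f\circ\iota_\lambda$. After composing with a fixed equivalence, we may assume $g=f_0$.

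For continuous $\phi:Y\to\mathbb R$ and $\chi\in C_c^\infty(E\setminus\{0\})$, consider the *test functional*
$$l(h)=\int\phi(h(y))\chi(y)\,dy.$$
We have
$$l(h\circ T)=|\det T|^{-1}\int\phi(h(y))\chi(T^{-1}y)\,dy.$$
So $h\mapsto l(h\circ T)$ is again a test functional. Moreover $l(f_\lambda\circ T)$ is smooth in $T$, and all its $T$-derivatives are jointly continuous in $(\lambda,T)$.

Suppose that $\xi\in\mathfrak{gl}(E)$ satisfies $\frac{d}{dt}l(g\circ e^{t\xi})=0$ at $t=0$ for all test functionals $l$. By the invariance just noted, this derivative then vanishes for all $t$. Test functionals separate continuous maps into $Y$, so $\xi$ lies in the Lie algebra $\mathfrak g$ of $G$.

Let $\mathfrak m$ be a complement of $\mathfrak g$ in $\mathfrak{gl}(E)$, of real dimension $m$. By the last paragraph there is an $m$-tuple $\Lambda$ of test functionals such that $\xi\mapsto\Lambda(g\circ e^\xi)$ is a local diffeomorphism $\mathfrak m\to\mathbb R^m$ at $0$. Call its local inverse $\Theta$.

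The implicit function theorem with a continuous parameter gives a continuous $\xi(\lambda)\in\mathfrak m$ on a small ball, with $\xi(0)=0$, such that $g_\lambda=f_\lambda\circ e^{\xi(\lambda)}$ satisfies $\Lambda(g_\lambda)=\Lambda(g)$. After shrinking the ball, $T\mapsto\Lambda(g_\lambda\circ T)$ has rank $m$ at the identity.

We claim that $g_\lambda=g$. By hypothesis, $g_\lambda=g\circ T_\lambda$ for some invertible $T_\lambda$. Consider the smooth map of $m$-manifolds
$$G\backslash GL_{\mathbb R}(E)\to\mathbb R^m,\qquad GT\mapsto\Lambda(g\circ T).$$
The coset $GT_\lambda$ is a regular point in the fibre over $\Lambda(g)$. Such points are isolated in that fibre, so there are only countably many of them. Hence only countably many functions $g_\lambda$ occur. Each continuous real function $\lambda\mapsto\phi(g_\lambda(y))$ therefore has countable range on a ball, and so is constant. This proves the claim.

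Thus $s=\iota_\lambda e^{\xi(\lambda)}$ has the first required property. The claim also gives $f_\lambda=g\circ e^{-\xi(\lambda)}$, so
$$\xi(\lambda)=-\Theta(\Lambda(f_\lambda)).$$
After inserting a cutoff in the last coordinate, each component of $\Lambda(f_\lambda)$ has the form $I_k(\lambda)$ for $|\lambda|\le1$. Shrink the ball once more, and replace these components by the approximations of Lemma 3.1. This defines the maps $s_j$. ∎

### 3.2. Frames with bounded Jacobian integral

**Proposition 3.3.** *For a suitable pole there is a frame $A$ with $f\circ A_z=g$ for all $z\in D$. If $q$ is even, $A$ can be chosen to be a uniform limit of smooth frames $A^j$ with $\sup_jM(A^j)<\infty$.*

*Proof.* By Lemma 3.2, the sets $\mathrm{Iso}(H)$ form a locally trivial principal $G$-bundle over $\mathbf P$. For any pole, its pullback to the disc $D$ is trivial. This gives a frame $A^0$ with $f\circ A^0_z=g$. From now on let $q$ be even.

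*Choice of the pole.* Take a finite cover of $\mathbf P$ from Lemma 3.2, with sections $s_i$ and approximations $s_{ij}$. Take a subordinate smooth partition of unity $\psi_i$. The functions
$$W_j=\sum_i\mathbf 1_{\operatorname{supp}\psi_i}|ds_{ij}|$$
are bounded in $L^q(\mathbf P)$.

Replacing $e$ by $Oe$, with $O$ an $\mathbb F$-linear isometry, replaces the family $H(z)$ by $OH(z)$. The Haar average over $O$ of $\int_DW_j(OH(z))^q\,dz$ equals $\operatorname{vol}(D)\int_{\mathbf P}W_j^q$. By Fatou's lemma we can choose the pole, and pass to a subsequence, so that
$$\sup_j\int_DW_j(H(z))^q\,dz<\infty.\tag{3}$$

*Construction of the frames.* Since $G$ is a closed subgroup, the map $(T,\xi)\mapsto Te^\xi$ is a diffeomorphism from $G\times\mathfrak m_0$ onto an open neighbourhood $\mathcal U$ of $G$. Here $\mathfrak m_0$ is a small ball in a complement of $\mathfrak g$. The retraction $r(Te^\xi)=T$ is smooth and commutes with left multiplication by $G$.

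Approximate $A^0$ uniformly by a smooth frame $\tilde A$. To do so, smooth it as a matrix-valued function and then project orthogonally onto $H(z)$. For injective $s$, write $s^{-1}=(s^*s)^{-1}s^*$. If the approximation is close enough, then $s_i(H(z))^{-1}\tilde A_z\in\mathcal U$ whenever $H(z)\in\operatorname{supp}\psi_i$.

With all sections evaluated at $H(z)$, define
$$A_z=s_i\,r(s_i^{-1}\tilde A_z),\qquad A_z^j=\sum_i\psi_i(H(z))\,s_{ij}\,r(s_{ij}^{-1}\tilde A_z).$$
In the first formula, $i$ is any index with $H(z)\in\operatorname{supp}\psi_i$. By equivariance the value does not depend on $i$, and it lies in $\mathrm{Iso}(H(z))$.

For large $j$, the maps $A^j$ are defined and smooth, and $A^j_z$ takes values in $H(z)$. They converge uniformly to $A$, so they are eventually frames. Each factor $s_{ij}r(s_{ij}^{-1}\tilde A_z)$ is a fixed smooth function of $(s_{ij},\tilde A_z)$, evaluated in a fixed compact subset of its domain. Therefore, for $v\in T_zD$,
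$$|\partial_vA^j|\le C|v|+CW_j(H(z))\,|dH(v)|.\tag{4}$$

*The cancellation.* Fix $y\in S_E$ and put $F(z)=A_z^jy\ne0$. At a given $z$, let $\kappa(v)$ be the orthogonal projection of $\partial_vu$ onto $H(z)$. If $\kappa(v)=0$, then $\partial_vu\in u\mathbb F$, and so $dH(v)=0$.

Differentiating $\langle u,F\rangle=0$ gives
$$\langle u,\partial_vF\rangle=-\langle\kappa(v),F\rangle.\tag{5}$$
In particular, the component of $\partial_vF$ normal to $H(z)$ has length at most $C|v|$.

Consider the real subspaces
$$Z_0=\ker\kappa\ \subset\ Z=\{v:\langle\kappa(v),F\rangle=0\}\ \subset\ T_zD.$$
The real codimension of $Z$ is at most $\delta$. Also $\kappa$ embeds $Z/Z_0$ in $\{x\in H(z):\langle x,F\rangle=0\}$, so $\dim_{\mathbb R}Z/Z_0\le q$.

Compute $|J_{A^j}|$ in an orthonormal basis adapted to $Z_0\subset Z$. By (5), the column $F$ and the columns belonging to $Z$ lie in $H(z)$. There are at least $N-\delta=d$ of them. If there are more than $d$, the determinant vanishes.

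Otherwise the matrix is block triangular with respect to $V=H(z)\oplus H(z)^\perp$. Its normal block is bounded, by (5). In the other block, $F$ and the columns belonging to $Z_0$ are bounded, by (4). At most $q$ columns remain, each of length at most $C(1+W_j(H(z)))$. Hence
$$|J_{A^j}(z,y)|\le C\bigl(1+W_j(H(z))\bigr)^q.$$
Now (3) completes the proof. ∎

### 3.3. End of the proof

**The case $X=V$.** Take $A$ from Proposition 3.3. Fix $y_0\ne0$, and put
$$\gamma(t)=g(ty_0),\qquad\Gamma=\{r>0:\gamma(rt)=\gamma(t)\text{ for all }t>0\}.$$
Then $\Gamma$ is a closed subgroup of the multiplicative group $(0,\infty)$.

By Lemma 2.1, every $x\neq0$ has the form $rA_zy_0$ with $r>0$. For such $x$ we have $f(tx)=\gamma(rt)$. If $\gamma$ is constant, so is $f$, and we are done. Otherwise $\Gamma$ is discrete, and
$$R(x)=\{r>0:f(tx)=\gamma(rt)\text{ for all }t>0\}$$
is a coset of $\Gamma$.

The map $(r,z)\mapsto rA_zy_0$ is a proper continuous surjection from $(0,\infty)\times D$ onto $V\setminus\{0\}$, so it is a quotient map. Its composition with $R$ is $(r,z)\mapsto r\Gamma$. Thus $R:V\setminus\{0\}\to(0,\infty)/\Gamma$ is continuous.

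Since $N\ge3$, the space $V\setminus\{0\}$ is simply connected. So $R$ lifts to a continuous positive function $p$, and $f=\gamma\circ p$. The ratio $p(tx)/(tp(x))$ is continuous, takes values in $\Gamma$, and equals $1$ at $t=1$. Hence $p$ is positively homogeneous; set $p(0)=0$.

Since $f(tA_zy)=g(ty)$, the coset $R(A_zy)$ does not depend on $z$. By connectedness of $D$, neither does
$$h(y):=p(A_zy).$$
We show that $h$ is a Euclidean norm.

If $q$ is even, apply Proposition 2.2 to the frames $A^j$. The errors $\eta$ tend to zero and $M(A^j)$ stays bounded, so $h^2\in\mathrm{Pol}_2$.

If $q$ is odd, then $\mathbb F=\mathbb R$ and $N$ is odd. Here we use Gromov's transitivity argument. Fix $z_0\in\partial D$. The maps $A_{z_0}^{-1}A_z$, for $z\in\partial D$, preserve $h$. By Lemma 2.1 they move the ray through $y_0$ to every ray. So the linear symmetry group of $h$ is transitive on rays. This group is compact, so it preserves a Euclidean norm, and $h$ must be a multiple of that norm.

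Thus $p^2$ is a quadratic form on every hyperplane. Every real two-dimensional subspace lies in a hyperplane. Lemma 2.3 with $\theta=0$ shows that $p$ is a Euclidean norm.

**General $X$.** Fix $x_0\ne0$, put $\gamma(t)=f(tx_0)$, and define $\Gamma$ as before. On each $(n+1)$-dimensional $V\ni x_0$ we have $f=\gamma(\|\cdot\|_V)$, for a Euclidean norm normalised by $\|x_0\|_V=1$. If $\gamma$ is constant, then $f$ is constant, and any Hermitian norm will do.

Otherwise $\Gamma$ is discrete. On $V\cap V'$, the ratio of the two norms is a continuous $\Gamma$-valued function on a real projective space, equal to $1$ at $x_0$. So the norms agree there, and they define one function $\|\cdot\|$ on $X$. Any three vectors $x_0,x,y$ lie in a common $V$. Hence $\|\cdot\|$ is a real norm satisfying the parallelogram law, and so is Euclidean.

**Scalars.** Let $\mathbb F\neq\mathbb R$ and let $f$ be nonconstant. If $f$ is circled, then $\|xa\|/\|x\|\in\Gamma$ for $|a|=1$. The unit scalars form a connected set, so this ratio is $1$.

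Suppose instead that the maps $T$ are $\mathbb F$-linear. The ratio $\|Tx\|/\|x\|$ takes values in $\Gamma$, so it is constant. Hence, for a fixed unit scalar $a$, the function $x\mapsto\|xa\|/\|x\|$ satisfies the hypothesis of Theorem A. By the part already proved, it is a function of a norm. It is also homogeneous of degree zero, so it is a constant $c$. The numbers $\|xa^j\|=c^j\|x\|$, $j\in\mathbb Z$, are bounded, so $c=1$. ∎

## 4. Proof of Theorem B

### 4.1. Covariance position

Let $h$ be continuous, positively homogeneous and positive on $E\setminus\{0\}$. Define a positive operator $\Sigma(h)$ and a function $h^\natural$ by
$$\Sigma(h)^2=d\cdot\frac{\int_{S_E}h(\theta)^{-d-2}\,\theta\otimes\theta\,d\theta}{\int_{S_E}h(\theta)^{-d}\,d\theta},\qquad h^\natural=h\circ\Sigma(h).$$
The operator $\Sigma(h)^2$ is $d+2$ times the average of $y\otimes y$ over $\{h\le1\}$. Hence
$$\Sigma(|\cdot|)=I,\qquad\Sigma(h\circ T)^2=T^{-1}\Sigma(h)^2(T^{-1})^*.$$
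It follows that $\Sigma(h)^{-1}T\,\Sigma(h\circ T)$ is orthogonal. So $(h\circ T)^\natural=h^\natural\circ O$ for some $O\in O(E)$.

On functions with fixed positive upper and lower bounds on $S_E$, the maps $\Sigma^{\pm1}$ are bounded and Lipschitz in the uniform norm. Consequently, if $h,h'\ge|\cdot|$ are $L$-Lipschitz and $\varepsilon\le1$, then
$$h'\le h\circ T\le(1+\varepsilon)h'\quad\Longrightarrow\quad\min_{O\in O(E)}\|h'^\natural-h^\natural\circ O\|_\infty\le C\varepsilon.\tag{6}$$

### 4.2. Quantitative lifting

The group $O(E)$ acts on $C(S_E)$ by $Oh=h\circ O^{-1}$. We use the Hilbert–Schmidt norm on matrices. Put
$$a=\dim_{\mathbb R} O(E),\qquad R=4N^3,\qquad\beta=R^{-(a+1)}.$$
Note that $2a\le(N-1)(N-2)$.

**Proposition 4.1.** *Let $\mathcal Q=[-\pi,\pi]^{N-1}$. Let $(z,y)\mapsto v_z(y)$ be an $L_1$-Lipschitz function on $\mathcal Q\times S_E$, bounded by $L_1$. Put $g=v_0$, and suppose that*
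$$\min_{O\in O(E)}\|v_z-Og\|_\infty\le L_1\varepsilon\qquad(z\in\mathcal Q).$$
*If $0<\varepsilon\le\varepsilon_0(N,L_1)$, there are $\sigma\in(0,\varepsilon^\beta]$ and $B:\mathcal Q\to O(E)$ such that*
$$\operatorname{Lip}B\le C\sigma^{-3N},\qquad\sup_z\|B_zv_z-g\|_\infty\le C\sigma^{3N^2},$$
*where $C=C(N,L_1)$.*

*Proof.* **Step 1: a weak norm.** Let $|\cdot|_*$ be the rotation-invariant Hilbert norm of the Sobolev space $H^{-2}(S_E)$.

Each $\xi\in\mathfrak{so}(E)$ acts as a first-order differential operator, and products of two such operators map $L^2$ boundedly into $H^{-2}$. So for continuous $h$, the orbit map $O\mapsto Oh\in H^{-2}$ is $C^2$. Its derivatives up to order two are bounded by $C\|h\|_\infty$. Since the action is isometric, we also have $|e^\xi h-h|_*\le|\xi h|_*$.

If the uniform norm and Lipschitz constant of $h$ are at most $2L_1$, then
$$\|h\|_\infty^{(d+5)/2}\le C|h|_*.\tag{7}$$
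To see this, test $h$ against a bump function of height one and radius $r=c\|h\|_\infty$, centred at a maximum point of $|h|$. The pairing has modulus at least $c'r^d$. The $H^2$ norm of the bump is at most $Cr^{(d-1)/2-2}$.

**Step 2: a spectral gap.** Put $t_j=\varepsilon^{R^{-j}}$. The linear map $\xi\mapsto\xi g$, from $\mathfrak{so}(E)$ to $H^{-2}$, has $a$ singular values. So one of the $a+1$ intervals $(t_j,t_{j+1}]$, $0\le j\le a$, contains none of them. Call it $(\tau,\sigma]$. Then
$$\varepsilon\le\tau=\sigma^R,\qquad\sigma\le\varepsilon^\beta.$$
There is an orthogonal splitting $\mathfrak{so}(E)=\mathfrak m\oplus\mathfrak h$ with
$$|\xi g|_*\ge\sigma|\xi|\quad(\xi\in\mathfrak m),\qquad|\zeta g|_*\le\tau|\zeta|\quad(\zeta\in\mathfrak h).$$
Let $\Pi$ be the orthogonal projection of $H^{-2}$ onto $\mathfrak mg$. Let $T:\mathfrak m\to\mathfrak mg$ be the map $\xi\mapsto\xi g$, so that $\|T^{-1}\|\le1/\sigma$. By the choice of $\varepsilon_0$, we may assume that $\sigma$ is as small as needed.

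**Step 3: local lifts.** Let $\mathcal Q'$ be a subcube of side at most $\sigma^3$, and fix $z_0\in\mathcal Q'$. Choose $B^0\in O(E)$ with $\|B^0v_{z_0}-g\|_\infty\le L_1\varepsilon$. Put $w_z=B^0v_z$. Then $\|w_z-g\|_\infty\le C\sigma^3$ on $\mathcal Q'$.

On the ball $\{\xi\in\mathfrak m:|\xi|\le\sigma^{3/2}\}$, consider
$$\Xi_z(\xi)=\xi-T^{-1}\Pi(e^\xi w_z-g).$$
Its derivative has norm at most $C\sigma^{-1}(\sigma^{3/2}+\sigma^3)\le1/2$. Also $|\Xi_z(0)|\le C\sigma^{-1}\|w_z-g\|_\infty\le C\sigma^2$. So $\Xi_z$ is a contraction of the ball. Its fixed point $\xi(z)$ satisfies
$$|\xi(z)|\le C\sigma^2,\qquad|\xi(z_0)|\le C\varepsilon/\sigma,\qquad\operatorname{Lip}\xi\le C/\sigma.$$
Put $k_z=e^{\xi(z)}w_z$. Then $\Pi(k_z-g)=0$ and $|k_{z_0}-g|_*\le C\varepsilon/\sigma$. Since $w_z$ is Lipschitz on $S_E$, we also have $\|k_z-g\|_\infty\le C\sigma^2$.

For each $z$ choose $O_z\in O(E)$ with $\|k_z-O_zg\|_\infty\le L_1\varepsilon$. This choice need not be continuous. It satisfies
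$$\|O_zg-g\|_\infty\le C\sigma^2,\qquad|\Pi(O_zg-g)|_*\le C\varepsilon.\tag{8}$$

**Step 4: the local error is much smaller than $\sigma^2$.** We claim that
$$|O_z-O_{z'}|\le\sigma^2\quad\Longrightarrow\quad|k_z-k_{z'}|_*\le C\tau/\sigma.\tag{9}$$

Write $O=O_z$. For $\xi\in\mathfrak m$ we have
$$\xi g=\xi(g-Og)+O\bigl((O^{-1}\xi O)g\bigr).$$
Split $O^{-1}\xi O$ into its $\mathfrak m$ and $\mathfrak h$ components. By (8), the $|\cdot|_*$-distance from $\xi g$ to $O(\mathfrak mg)$ is at most
$$C(\sigma^2+\tau)|\xi|\le C\sigma|\xi g|_*.$$
Thus the orthogonal projection from $\mathfrak mg$ to $O(\mathfrak mg)$ has all singular values at least $1/2$. The two spaces have the same finite dimension, so the same holds for the adjoint, which is the restriction of $\Pi$. Therefore
$$|\Pi O(\xi g)|_*\ge\tfrac12\sigma|\xi|\qquad(\xi\in\mathfrak m).\tag{10}$$

Under the hypothesis of (9), the inverse function theorem gives $O_{z'}=Oe^\xi e^\zeta$, with $\xi\in\mathfrak m$, $\zeta\in\mathfrak h$ and $|\xi|+|\zeta|\le C\sigma^2$. The constant is uniform because the splitting is orthogonal. By Step 1,
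$$|O_{z'}g-Og-O(\xi g)|_*\le C(|\xi|^2+\tau).$$
Apply $\Pi$ and use (8) and (10). This gives $\frac12\sigma|\xi|\le C(\varepsilon+\tau+|\xi|^2)$. Since $|\xi|\le C\sigma^2$ and $\varepsilon\le\tau$, we get $|\xi|\le C\tau/\sigma$. The last display now yields (9).

Cover $O(E)$ by at most $C\sigma^{-2a}$ sets of diameter at most $\sigma^2$. By (9), the range of $z\mapsto|k_z-g|_*$ is covered by that many sets of diameter at most $C\tau/\sigma$. This range is an interval, because $k_z$ is continuous on $\mathcal Q'$. It also contains a number at most $C\varepsilon/\sigma$. Hence
$$|k_z-g|_*\le C\tau\sigma^{-2a-1}\qquad(z\in\mathcal Q').$$

**Step 5: gluing.** Call $B$ a *$(K,\eta)$-lift* on a box if it is a $K$-Lipschitz map into $O(E)$ with $|B_zv_z-g|_*\le\eta$ there. We have shown that $e^{\xi(z)}B^0$ is a $(C/\sigma,\ C\tau\sigma^{-2a-1})$-lift on $\mathcal Q'$. We now follow the usual proof that a bundle over a cube is trivial, keeping track of constants.

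Suppose that two adjacent boxes share a full face, and carry a $(K,\eta)$-lift $B$ and a $(K',\eta')$-lift $B'$. Let $\bar z$ denote the projection of $z$ onto that face. Extend $B$ to the second box by
$$B_z=B_{\bar z}(B'_{\bar z})^{-1}B'_z.$$
The action is isometric, so
$$|B_zv_z-g|_*\le|B'_zv_z-g|_*+|g-B'_{\bar z}v_{\bar z}|_*+|B_{\bar z}v_{\bar z}-g|_*.$$
The metric on $O(E)$ is bi-invariant. So the result is a $(K+2K',\eta+2\eta')$-lift on the union.

Divide each side of $\mathcal Q$ into $\nu=\lceil2\pi\sigma^{-3}\rceil$ equal parts. Gluing a row of $\nu$ boxes multiplies both bounds by at most $2\nu$. Doing this in each coordinate direction in turn costs a factor $(2\nu)^{N-1}\le C\sigma^{-3(N-1)}$. We obtain $B$ on $\mathcal Q$ with $\operatorname{Lip}B\le C\sigma^{-3N}$ and
$$|B_zv_z-g|_*\le C\sigma^{R-2a-3N+2}\le C\sigma^{R-N^2}.$$
Finally, $(d+5)/2\le7N/6$ and $R-N^2\ge3N^2\cdot7N/6$. So (7) gives the uniform estimate. ∎

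### 4.3. Conclusion

We may assume that $\varepsilon$ is small. Otherwise the norm $|\cdot|$ works after enlarging $C$, since $|x|\le p(x)\le L|x|$.

Fix $V=\mathbb F^{n+1}\subset\mathbb F^\ell$ and a pole. Since $D$ is contractible, there is a smooth frame $U$ consisting of isometries. Put $v_z=(p\circ U_z)^\natural$ for $z\in D$. Extend this family to $\mathcal Q$ by composing with the nearest-point retraction onto $D$.

By (6), Proposition 4.1 applies, with $g=v_0$ and $L_1=L_1(N,L)$. The frame
$$A_z=U_z\,\Sigma(p\circ U_z)\,B_z^{-1}$$
satisfies $p(A_zy)=(B_zv_z)(y)$ for $y\in S_E$.

Extend the matrix function $\Sigma(p\circ U_z)B_z^{-1}$ beyond $D$ by the same retraction, and mollify it at a sufficiently small scale. This gives a smooth frame, still denoted by $A$, with
$$|p(A_zy)-g(y)|\le C\sigma^{3N^2},\qquad M(A)\le C\sigma^{-3N(N-1)}.$$
By Proposition 2.2,
$$\operatorname{dist}(g^2,\mathrm{Pol}_2)\le C\sigma^{3N/(N+2)}\le C\varepsilon^\beta.$$

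By $(*_\varepsilon)$, it follows that $p^2$ is within $C\varepsilon^\beta|x|^2$ of a quadratic form on every $n$-dimensional subspace of $\mathbb F^\ell$. Lemma 2.3 gives a single quadratic form $Q$ with
$$|p(x)^2-Q(x)|\le C\varepsilon^\beta|x|^2\qquad(x\in\mathbb F^\ell).$$
If $p$ is circled, averaging $Q$ over the unit scalars preserves this estimate. Since $p\ge|\cdot|$, the form $Q$ is positive definite for small $\varepsilon$. A suitable multiple of $\sqrt Q$ then satisfies the conclusion with exponent $\beta$. Since $R\le N^5$ and $a+1\le N^2/2$, we have $\beta\ge N^{-3N^2}$.

If $p$ is an $\mathbb F$-norm, the John ellipsoid of its unit ball is unique, and hence circled. So there are $\mathbb F$-linear coordinates in which $|x|\le p(x)\le\sqrt{\delta\ell}\,|x|$. We may then take $L=\sqrt{\delta\ell}$. ∎

## 5. Proof of Theorem C

Every plane lies in a three-dimensional subspace. By John's theorem and Lemma 2.3, it therefore suffices to treat $\mathbb R^3$.

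Suppose the theorem fails there. Then there is a sequence of norms $p$ satisfying $(*_\varepsilon)$, at Banach–Mazur distance $1+\Delta$ from Euclidean space, with $\varepsilon/\Delta\to0$. We usually suppress the index $\nu$ of the sequence. Since $\Delta$ is bounded, $\varepsilon\to0$. Theorem B then gives $\Delta\to0$.

**Step 1: normalisation.** Choose coordinates with $|x|\le p(x)\le(1+\Delta)|x|$. A subgradient $\xi$ of $p$ at a unit vector $x$ satisfies $|\xi|\le1+\Delta$ and $\xi\cdot x\ge1$. Thus $|\xi-x|^2\le3\Delta$. So $\phi=p-|\cdot|$ is $\sqrt{3\Delta}$-Lipschitz.

Let $\mathcal S\cong SO(3)$ be the space of linear isometric embeddings $U:\mathbb R^2\to\mathbb R^3$. Let $e_t=(\cos t,\sin t)$, and let $R_s$ be the rotation of $\mathbb R^2$ by $s$. Put
$$\Sigma_U=\Sigma(p\circ U)=I+O(\Delta),\qquad v_U(t)=p(U\Sigma_Ue_t).$$
Then $v_{UR_s}(t)=v_U(t+s)$, and
$$v_U(t)=|\Sigma_Ue_t|+\phi(Ue_t)+O(\Delta^{3/2}).\tag{11}$$
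The first term on the right is $O(\Delta)$-Lipschitz in $t$.

Fix $U_0$ and put $g=v_{U_0}$. By (6), each $v_U$ is within $C\varepsilon$ of a translate of $g(t)$ or of a translate of $g(-t)$. These two alternatives define nonempty closed subsets that cover the connected space $\mathcal S$, so they intersect. Hence $g(-t)$ is within $2C\varepsilon$ of a translate of $g$. It follows that every $v_U$ is within $C_0\varepsilon$ of a translate of $g$, for an absolute constant $C_0$.

Write $\operatorname{osc}g=\max g-\min g$. Lemma 2.3 gives $\Delta\le C(\operatorname{osc}g+\varepsilon)$. So eventually
$$\operatorname{osc}g\ge c\Delta\tag{12}$$
for an absolute constant $c>0$.

**Step 2: small translations are not approximate symmetries.** We use the following form of the hairy ball theorem, a tool applied to this problem in [AMU, AF].

> (H) If $k\ne0$ is an integer and $F:\mathcal S\to\mathbb C$ is continuous with $F(UR_s)=e^{iks}F(U)$, then $F$ has a zero.

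Indeed, otherwise $F/|F|$ would induce a nonzero homomorphism from the finite group $\pi_1(SO(3))$ to $\mathbb Z$.

Applying (H) to the Fourier coefficients of $v_U$ gives $|\hat g(k)|\le C_0\varepsilon$ for every $k\ne0$. Put
$$\omega(s)=\|g(\cdot+s)-g\|_\infty.$$
Fix $r\in(0,1)$ and a smooth probability density $\kappa$ supported in $[-r,r]$. Its Fourier coefficients are summable, so $\operatorname{osc}(g*\kappa)\le C_r\varepsilon$. Also $\|g-g*\kappa\|_\infty\le\max_{[0,r]}\omega$. By (12),
$$\max_{[0,r]}\omega\ge(c/2-o(1))\Delta.\tag{13}$$

Let $\Omega(s)$ be the maximum of $|\phi(x)-\phi(x')|$ over unit vectors at angle $s$. For every $U$ we have $\|v_U(\cdot+s)-v_U\|_\infty=\omega(s)+O(\varepsilon)$. Using (11) and maximising over $U$, we get, uniformly for $s\in[0,1]$,
$$|\omega(s)-\Omega(s)|\le C\Delta s+o(\Delta).$$

If $s'\le s\le1$, then two points of $S^2$ at angle $s'$ are both at angle $s$ from some third point. So $\Omega(s')\le2\Omega(s)$. Together with (13), this gives
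$$\omega(s)\ge(c/4-C's-o(1))\Delta\qquad(r\le s\le1),$$
with $C'$ absolute. Thus there is an absolute $s_0>0$ such that, for every fixed $r\in(0,s_0)$,
$$\liminf_{\nu\to\infty}\ \min_{[r,s_0]}\omega_\nu/\Delta_\nu>0.\tag{14}$$

**Step 3: contradiction.** Take limits along a free ultrafilter, and define
$$Z=\{\lim s_\nu:\ \lim\omega_\nu(s_\nu)/\Delta_\nu=0\}\subset\mathbb R/2\pi\mathbb Z.$$
Each $\omega_\nu$ is even and subadditive, so $Z$ is a subgroup. By (14) it misses $(0,s_0)$. Hence it is finite, say of order $k$.

Since $\varepsilon/\Delta\to0$, for ultrafilter-almost every index the set $\{\omega\le4C_0\varepsilon\}$ lies within $\pi/(3k)$ of $Z$. Otherwise a choice of offending points would have a limit that both belongs to $Z$ and is at positive distance from it.

Fix such an index, and put
$$K_U(s)=\max\bigl(0,\ 2C_0\varepsilon-\|v_U(\cdot+s)-g\|_\infty\bigr),\qquad F(U)=\int_0^{2\pi}K_U(s)e^{-iks}\,ds.$$
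The function $F$ is continuous, and $F(UR_s)=e^{iks}F(U)$.

By Step 1, for every $U$ there is $s'$ with $K_U(s')>0$. If also $K_U(s)>0$, then $\omega(s-s')\le4C_0\varepsilon$, and so $\cos k(s-s')\ge1/2$. Therefore $\operatorname{Re}(e^{iks'}F(U))>0$. So $F$ has no zero, which contradicts (H). ∎
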